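\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Ib}{\mathbb{I}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Emve}{\E_{\textnormal{mve}}}
\newcommand{\Esdp}{\E_{\textnormal{sdp}}}
\newcommand{\ee}{\mathbf e}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\lcp}{lcp}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{assume}{Assumption}

\begin{document}

\title{Optimal Inapproximability of\\ Minimum Volume Circumscribing Ellipsoids}
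\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponent with which the L\"owner--John ellipsoid of a polytope in $\RR^K$, given by linear inequalities, can be approximated in polynomial time. For every $\varepsilon>0$, we prove that it is NP-hard to approximate its radius, i.e., the $K$-th root of its volume, within a factor of $K^{1/4-\varepsilon}$, even if there are at most $2K$ inequalities. This establishes a strong form of a conjecture of Khachiyan and Todd. The exponent $1/4$ is best possible for polytopes with polynomially many facets, because the semidefinite program of Mittal and Hanasusanto attains it. As applications, we obtain the optimal hardness factor $K^{1/2-\varepsilon}$ for maximizing the squared Euclidean norm over a polytope, and $K^{1/4-\varepsilon}$ for the diameter and the circumradius. The reduction is deterministic and does not use the PCP theorem. It rests on a hash tree in which a tree code allows all levels to share one short key.
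\end{abstract}

\section{Introduction}

The \emph{minimum volume ellipsoid problem} (MVEP) asks for the smallest ellipsoid $\Emve$ that contains a given set $\Pc\subset\RR^K$. Its solution, the \emph{L\"owner--John ellipsoid}, is a standard outer approximation in optimization, control and statistics \cite{todd}. We study the following inputs.

\begin{assume}\label{as:set}
The set $\Pc=\{\bm x\in\RR^K:\bm S\bm x\le\bm t\}$ is bounded and has nonempty interior. It is specified by a rational matrix $\bm S$ with $J$ rows and a rational vector $\bm t$.
\end{assume}

\noindent We measure an ellipsoid by its \emph{radius}, which is the radius of a ball with the same volume. An approximation factor of $\rho$ thus corresponds to a factor of $\rho^K$ in volume.

If a polytope is given by its vertices, then $\Emve$ can be approximated to any fixed accuracy in polynomial time \cite{khachiyan}. The same holds for the largest ellipsoid \emph{inside} a polytope given by inequalities \cite{KT}. Khachiyan and Todd \cite{KT} conjectured that, in contrast, approximating $\Emve$ to arbitrary accuracy is NP-hard under Assumption~\ref{as:set}; see also the discussion in \cite{BK}. The usual evidence is that it is hard to test whether a \emph{given} ball contains $\Pc$ \cite{FO}. That result does not say how well the smallest volume can be approximated when the ellipsoid may be chosen freely.

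On the algorithmic side, dilating the largest inscribed ellipsoid gives the factor $K$ \cite{john,KT}. Mittal and Hanasusanto \cite{MH} reformulate the MVEP as a generalized copositive program and derive from it a semidefinite program (SDP). They prove that the SDP is never worse than the dilation method, and they find it to be far better in experiments. They close by asking for its worst-case suboptimality. Their reformulation also admits a hierarchy of stronger tractable approximations, so behind this question lies a larger one: what is the best factor that \emph{any} polynomial-time method can guarantee?

The closest known lower bounds concern the maximization of a quadratic function over $\Pc$. Maximizing the Euclidean norm is NP-hard \cite{FO,BGKL}, and Brieden \cite{brieden} shows that it is NP-hard to approximate within any constant. For general quadratic objectives, Bellare and Rogaway \cite{BR} and Feige and Lov\'asz \cite{FL} rule out factors of the form $2^{\log^\delta K}$ with $\delta<1$, assuming that NP has no quasi-polynomial time algorithms. Under a similar assumption, Bhattiprolu \cite{bhattiprolu} recently obtained the factor $2^{\log^{1-\varepsilon}K}$ for maximizing the Euclidean norm over a section of the $\ell_1$-ball. Polynomial lower bounds are known for bodies given by an oracle \cite{BGKKLS}, but they do not apply to explicit inequalities. We are not aware of a hardness factor $K^\delta$ with fixed $\delta>0$ for the MVEP or for Euclidean norm maximization.

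In this article, we prove that the MVEP is NP-hard to approximate within $K^{1/4-\varepsilon}$. We encode a truth assignment $\bm z\in\{0,1\}^n$ by the table of its hash values under all keys, written as a $0$--$1$ vector. Tables of different assignments are nearly orthogonal. The difficulty is to certify this with polynomially many linear inequalities, which must also control all fractional solutions. A hash tree \cite{WC,merkle} is local enough for this purpose, but a fresh key on each level leads to quasi-polynomial size. We let all levels use the \emph{same} key and reveal it one symbol at a time, with each level running one step behind the level below it. Linear nonanticipativity constraints prevent a fractional solution from looking ahead in the key, and a tree code prevents it from erasing a difference once that difference has appeared.

Several ingredients come from earlier work. Tree codes and their random convolutional construction are due to Schulman \cite{schulman}; see also \cite{pudlak}. Linear descriptions of randomized sequential strategies are classical \cite{KMS}. Tables with one position for each evaluation point and each value also occur in OpenAI's recent polynomial-factor hardness proof for the closest vector problem and in its successors; see \cite{HS,gao}. Those proofs decode through power sums over a finite field, whereas our constraints are real linear inequalities and our analysis is probabilistic.

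Our contributions are as follows.
\begin{enumerate}[1)]
\item We construct polytopes with polynomial-size extended formulations that contain the tables of all assignments with $z_i=0$ and with $z_i=1$, respectively, and that are nearly orthogonal to each other (Theorem~\ref{thm:gadget}).
\item We prove that it is NP-hard to distinguish polytopes that lie in a ball of radius $K^\varepsilon$ from polytopes for which $\Emve$ has radius at least $K^{1/4-\varepsilon}$ (Theorem~\ref{thm:main}). This is our main result. A short rounding argument shows that the SDP of \cite{MH} achieves the factor $O((K\log J)^{1/4})$. Hence, for polytopes with polynomially many facets, that SDP has the best exponent among all polynomial-time algorithms unless $\mathrm P=\mathrm{NP}$.
\item We deduce the optimal hardness exponents for Euclidean norm maximization, the diameter, the circumradius and the largest inscribed simplex (Corollary~\ref{cor:apps}).
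\end{enumerate}

Section~\ref{sec:gadget} constructs the nearly orthogonal polytopes. Section~\ref{sec:hard} proves the main result and discusses its tightness. Section~\ref{sec:apps} contains the applications, and Section~\ref{sec:conc} concludes. The rounding argument is given in the appendix.

\subsection{Preliminaries}

\paragraph{Notation} We write $[n]=\{1,\dots,n\}$. The symbol $\norm{\cdot}$ denotes the Euclidean norm, with matrices treated as vectors, and $\BB^d$ is the unit ball of $\RR^d$. The all-ones vector is $\ee$, the standard basis vectors are $\ee_i$, and the identity matrix is $\Ib$. For a word $w$, we let $w_{\le j}$ be its prefix of length $j$. The length of the longest common prefix of two words is $\lcp(w,w')$. If $f$ is a map between finite sets, then $\bm\chi(f)$ is the indicator vector of its graph: its entry at $(s,w)$ is $1$ if $f(s)=w$, and $0$ otherwise.

\paragraph{Ellipsoids} As in \cite{MH}, we put $\E(\bm A,\bm b)=\{\bm x\in\RR^K:\norm{\bm A\bm x+\bm b}\le1\}$ for a positive definite matrix $\bm A$. The radius of this ellipsoid is $\Rad(\E(\bm A,\bm b))=\det(\bm A)^{-1/K}$.

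\paragraph{Formulations} A \emph{formulation} of a polytope $\Qc\subset\RR^D$ is a rational system $\bm B\bm\xi\le\bm\beta$ whose solution set $\widehat\Qc$ is nonempty and bounded, together with $D$ designated variables onto which $\widehat\Qc$ projects to give $\Qc$. Its \emph{size} is the number of variables plus the number of inequalities, where an equation counts twice. For every $\omega\ge0$, we have
\begin{equation}\label{eq:homog}
\bm B\bm\xi\le\omega\bm\beta\quad\Longleftrightarrow\quad\bm\xi\in\omega\widehat\Qc .
\end{equation}
The case $\omega=0$ holds because $\widehat\Qc$ is nonempty and bounded.

\section{Nearly Orthogonal Polytopes}\label{sec:gadget}

We fix an integer $c\ge3$ and a prime $q\ge(8c)^c$, and we let $\FF$ be the field with $q$ elements. Both $c$ and $q$ are constants. For an integer $m\ge1$, we define
\begin{equation}\label{eq:params}
n=2^m,\qquad T=cm,\qquad W=\FF^T,\qquad H=|W|=q^{cm}.
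\end{equation}
Note that $H=n^{c\log_2q}$ is polynomial in $n$. The set $W$ serves both as the set of keys and as the set of hash values. The main result of this section is the following.

\begin{theorem}\label{thm:gadget}
There are maps $f_{\bm z}:W\to W$ for $\bm z\in\{0,1\}^n$, and polytopes $\Lambda_{i,a}\subseteq[0,1]^{W\times W}$ for $i\in[n]$ and $a\in\{0,1\}$, with the following properties.
\begin{enumerate}[(i)]
\item For all $\bm z$ and $i$, we have $\bm\chi(f_{\bm z})\in\Lambda_{i,z_i}$.
\item For all $i$, all $\bm y\in\Lambda_{i,0}$ and all $\bm y'\in\Lambda_{i,1}$, we have $\bm y^\top\bm y'\le H^{3/c}$.
\item Each $\Lambda_{i,a}$ has a formulation of size $O(mH^3)$ that can be computed in time polynomial in $n$.
\end{enumerate}
\end{theorem}

Since $\norm{\bm\chi(f_{\bm z})}^2=H$, the inner products in (ii) are comparatively small when $c$ is large. Moreover, the vectors $\bm\chi(f_{\bm z})$ have length $H^{1/2}$ in dimension $H^2$, which is the origin of the exponent $1/4$.

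The proof needs two lemmas. The first provides a linear tree code \cite{schulman,pudlak}, and we include its short proof in order to fix the parameters. Given $G_1,\dots,G_T\in\FF^{2c}$ and $u\in W$, let
\[
C_j(u)=\sum_{i=1}^j u_i\,G_{j-i+1}\in\FF^{2c}\quad\text{for } j\in[T],\qquad C_0(u)=0 .
\]

\begin{lemma}\label{lem:tree}
In time polynomial in $n$, one can find $G_1,\dots,G_T$ with the following property. If $u,u'\in W$ have $\lcp(u,u')=k<T$ and $\ell\in[T-k]$, then $C_j(u)\ne C_j(u')$ for at least $(1-1/c)\ell$ indices $j\in\{k+1,\dots,k+\ell\}$.
\end{lemma}

\begin{proof}
Put $\delta_i=u_{k+i}-u'_{k+i}$ for $i\in[\ell]$. Then $\delta_1\neq0$ and
\begin{equation}\label{eq:conv}
C_{k+j}(u)-C_{k+j}(u')=\sum_{i=1}^j\delta_i\,G_{j-i+1}\qquad\forall j\in[\ell].
\end{equation}
It suffices that, for every $\ell\in[T]$ and every $\delta\in\FF^\ell$ with $\delta_1\ne0$, at most $\ell/c$ of the sums in \eqref{eq:conv} vanish. Choose the $G_j$ independently and uniformly. The $j$-th sum equals $\delta_1G_j$ plus a function of $G_1,\dots,G_{j-1}$, so the $\ell$ sums are independent and uniform on $\FF^{2c}$. More than $\ell/c$ of them vanish with probability at most $2^\ell(q^{-2c})^{\ell/c}=2^\ell q^{-2\ell}$. By a union bound over $\ell$ and $\delta$, the failure probability is at most $\sum_{\ell\ge1}(2/q)^\ell<1$. A good choice therefore exists. We find one by testing each of the $H^{2c}$ candidates against the at most $2H$ words $\delta$.
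\end{proof}

We fix such a code and use it to compress two words into one. For $u,v\in W$ and $j\in[T]$, let $p_j^{u,v}$ be the polynomial over $\FF$ of degree less than $4c$ whose coefficient vector is the concatenation of $C_{j-1}(u)$ and $C_{j-1}(v)$. For a key $s\in W$, define
\begin{equation}\label{eq:g}
g(s,u,v)=\big(p_1^{u,v}(s_1),\dots,p_T^{u,v}(s_T)\big)\in W .
\end{equation}
The polynomial $p_j^{u,v}$ depends only on $u_{\le j-1}$ and $v_{\le j-1}$. This delay of one step is what will allow us to reuse the key. From now on, we regard a pair $(u,v)$ as a word of length $T$ over the alphabet $\FF^2$.

Next, we describe the fractional counterparts of hash tables. A \emph{kernel} over an alphabet $\Omega$ is a nonnegative vector $\bm y\in\RR^{W\times\Omega^T}$ with $\sum_w y(s,w)=1$ for all $s\in W$. The kernel is \emph{causal} if, for all $j\in[T]$ and $\alpha\in\Omega^j$,
\begin{equation}\label{eq:causal}
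\sum_{w:\,w_{\le j}=\alpha}y(s,w)\quad\text{depends on $s$ only through } s_{\le j}.
\end{equation}
We impose \eqref{eq:causal} by equating the sum at $s$ with the sum at $(s_1,\dots,s_j,0,\dots,0)$. Thus the causal kernels over $\FF^2$ form a polytope with a formulation of size $O(H^3)$. A kernel $\bm\nu$ over $\FF^2$ determines three kernels over $\FF$, each of which is linear in $\bm\nu$:
\[
\nu^{\mathrm L}(s,u)=\sum_v\nu(s,u,v),\qquad
\nu^{\mathrm R}(s,v)=\sum_u\nu(s,u,v),\qquad
\nu^{g}(s,w)=\sum_{(u,v):\,g(s,u,v)=w}\nu(s,u,v).
\]
Finally, we measure for how long two kernels $\bm y,\bm y'$ over $\FF$ tend to agree. Let $\lambda=q^{1-2/c}$ and
\begin{equation}\label{eq:Phi}
\Phi(\bm y,\bm y')=\frac1H\sum_{s,w,w'\in W}y(s,w)\,y'(s,w')\,\lambda^{\lcp(w,w')}.
\end{equation}
The next lemma is the central estimate. It shows that one compression step increases $\Phi$ by a factor that does not depend on $T$, no matter how the other input of the step is chosen.

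\begin{lemma}\label{lem:step}
If $\bm\nu$ and $\bar{\bm\nu}$ are causal kernels over $\FF^2$, then
\[
\Phi(\bm\nu^g,\bar{\bm\nu}^g)\le2\lambda\,\min\big\{\Phi(\bm\nu^{\mathrm L},\bar{\bm\nu}^{\mathrm L}),\ \Phi(\bm\nu^{\mathrm R},\bar{\bm\nu}^{\mathrm R})\big\}.
\]
\end{lemma}

\begin{proof}
Draw $s$ uniformly from $W$. Given $s$, draw $(u,v)$ from $\nu(s,\cdot)$ and, independently, $(\bar u,\bar v)$ from $\bar\nu(s,\cdot)$. Put $w=g(s,u,v)$ and $\bar w=g(s,\bar u,\bar v)$, and let
\[
\tau=\min\{\lcp(u,\bar u),\lcp(v,\bar v)\},\qquad\tau^*=\lcp(w,\bar w).
\]
The three values of $\Phi$ in the statement are $\EE[\lambda^{\tau^*}]$, $\EE[\lambda^{\lcp(u,\bar u)}]$ and $\EE[\lambda^{\lcp(v,\bar v)}]$. Since $\lambda\ge1$, it suffices to show that $\EE[\lambda^{\tau^*}]\le2\lambda\,\EE[\lambda^\tau]$.

Let $\Fc_j$ be the $\sigma$-algebra generated by the first $j$ symbols of $s,u,v,\bar u,\bar v$. Consider the probability that $s$ takes a given value and that $(u,v)$ and $(\bar u,\bar v)$ have given prefixes of length $j-1$. It equals $1/H$ times a product of two sums of the form \eqref{eq:causal}, so it does not depend on $s_j,\dots,s_T$. Hence $s_j$ is uniform on $\FF$ and independent of $\Fc_{j-1}$.

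The polynomials $p_j=p_j^{u,v}$ and $\bar p_j=p_j^{\bar u,\bar v}$ are $\Fc_{j-1}$-measurable. Let $I_j$ be the indicator of the event $p_j\ne\bar p_j$, and put $\theta=q/(4c)$. Two distinct polynomials of degree less than $4c$ agree at fewer than $4c$ points. Therefore $\PP(w_j=\bar w_j\mid\Fc_{j-1})\le\theta^{-I_j}$, and
\[
Z_j=\prod_{i=1}^j\Big(\theta^{I_i}\,\mathbf 1\{w_i=\bar w_i\}\Big),\qquad j=0,\dots,T,
\]
is a nonnegative supermartingale with respect to $(\Fc_j)$. Since $q^{1/c}\ge8c$, we also have
\begin{equation}\label{eq:theta}
\theta^{1-1/c}\ge\frac{q^{1-1/c}}{4c}\ge2\lambda .
\end{equation}

Fix $k\in\{0,\dots,T-1\}$. The event $\{\tau=k\}$ belongs to $\Fc_{k+1}$. On this event, $p_j=\bar p_j$ for all $j\le k+1$, so $Z_{k+1}=1$ and $\tau^*\ge k+1$. Let $0\le\ell\le T-k-1$. On the same event, we apply Lemma~\ref{lem:tree} to a pair among $(u,\bar u)$ and $(v,\bar v)$ that attains the minimum defining $\tau$. It shows that $I_j=1$ for at least $(1-1/c)\ell$ indices $j\in\{k+2,\dots,k+1+\ell\}$. If in addition $\tau^*\ge k+1+\ell$, then \eqref{eq:theta} gives $Z_{k+1+\ell}\ge(2\lambda)^\ell$. Consequently,
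\[
(2\lambda)^\ell\,\PP(\tau=k,\ \tau^*\ge k+1+\ell)\le\EE\big[Z_{k+1+\ell}\mathbf 1\{\tau=k\}\big]\le\EE\big[Z_{k+1}\mathbf 1\{\tau=k\}\big]=\PP(\tau=k).
\]
Summing over the possible values of $\tau^*$, we obtain
\[
\EE\big[\lambda^{\tau^*}\mathbf 1\{\tau=k\}\big]\le\sum_{\ell\ge0}\lambda^{k+1+\ell}(2\lambda)^{-\ell}\,\PP(\tau=k)=2\lambda\cdot\lambda^k\,\PP(\tau=k).
\]
The resulting bound also holds for $k=T$, because $\tau^*\le T$. Summing over $k$ completes the proof.
\end{proof}

\noindent We can now assemble the hash tree.

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Take a complete binary tree of depth $m$ with leaves indexed by $[n]$. Given $\bm z$, we attach a map $f^\gamma_{\bm z}:W\to W$ to each node $\gamma$. At leaf $i$, it is the constant map with value $(z_i,0,\dots,0)$. At a node $\gamma$ with left child $\gamma'$ and right child $\gamma''$, it is
\[
f^\gamma_{\bm z}(s)=g\big(s,f^{\gamma'}_{\bm z}(s),f^{\gamma''}_{\bm z}(s)\big).
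\]
Let $f_{\bm z}$ be the map at the root. By \eqref{eq:g} and induction, the first $j$ symbols of $f_{\bm z}^\gamma(s)$ depend only on $s_{\le j}$.

Fix $i$ and $a$, and let $\gamma_0,\dots,\gamma_m$ be the path from leaf $i$ to the root. Let $b_k\in\{\mathrm L,\mathrm R\}$ indicate whether $\gamma_{k-1}$ is the left or the right child of $\gamma_k$. Let $\bm y_0$ be the indicator vector of the graph of the constant map with value $(a,0,\dots,0)$. We define $\Lambda_{i,a}$ as the projection onto $\bm y_m$ of the solution set of the system
\begin{equation}\label{eq:Lambda}
\bm\nu_k\text{ is a causal kernel over }\FF^2,\qquad\bm\nu_k^{b_k}=\bm y_{k-1},\qquad\bm\nu_k^g=\bm y_k\qquad\forall k\in[m].
\end{equation}

If $z_i=a$, then we obtain a solution by setting $\bm y_k=\bm\chi(f^{\gamma_k}_{\bm z})$ and letting $\bm\nu_k$ be the indicator vector of the graph of $s\mapsto(f^{\gamma'}_{\bm z}(s),f^{\gamma''}_{\bm z}(s))$, where $\gamma',\gamma''$ are the children of $\gamma_k$. This proves (i). In particular, \eqref{eq:Lambda} is feasible. All its variables lie in $[0,1]$, its size is $O(mH^3)$, and it can be written down in polynomial time by Lemma~\ref{lem:tree}. This proves (iii).

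For (ii), let $(\bm y_k,\bm\nu_k)$ and $(\bm y'_k,\bm\nu'_k)$ solve \eqref{eq:Lambda} for $(i,0)$ and $(i,1)$, respectively. Both systems use the same sequence $b_1,\dots,b_m$. The two words at the leaf differ in their first symbol, so $\Phi(\bm y_0,\bm y_0')=1$. Applying Lemma~\ref{lem:step} $m$ times gives $\Phi(\bm y_m,\bm y'_m)\le(2\lambda)^m\le q^m$. Keeping only the terms with $w=w'$ in \eqref{eq:Phi}, we conclude that
\[
\bm y_m^\top\bm y_m'\le H\lambda^{-T}\,\Phi(\bm y_m,\bm y_m')\le q^{2T/c}\,q^m=q^{3m}=H^{3/c}.\qedhere
\]
\end{proof}

\section{Hardness of Approximation for Polytopes}\label{sec:hard}

In this section, we use Theorem~\ref{thm:gadget} to reduce 3SAT to the MVEP.

\begin{theorem}\label{thm:main}
For every fixed $\varepsilon>0$, there is a deterministic polynomial-time algorithm that maps a 3SAT formula to a polytope $\Pc\subset\RR^K$ satisfying Assumption~\ref{as:set}, with $K\ge2$ and $J\le2K$, such that:
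\begin{enumerate}[(i)]
\item if the formula is satisfiable, then $\Rad(\Emve)\ge K^{1/4-\varepsilon}$;
\item if the formula is unsatisfiable, then $\Pc\subseteq K^\varepsilon\,\BB^K$, and hence $\Rad(\Emve)\le K^\varepsilon$.
\end{enumerate}
\end{theorem}

We first record the consequence for approximation algorithms, which follows by applying the theorem with $\varepsilon/3$ in place of $\varepsilon$.

\begin{corollary}\label{cor:main}
For every fixed $\varepsilon\in(0,1/4)$, it is NP-hard to estimate $\Rad(\Emve)$ within a factor of $K^{1/4-\varepsilon}$, even when $J\le2K$. In particular, unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm always returns an ellipsoid that contains $\Pc$ and whose volume is at most $K^{(1/4-\varepsilon)K}$ times that of $\Emve$.
\end{corollary}

A single long vector in $\Pc$ does not force $\Emve$ to have a large volume. We need long vectors in almost all directions, although we have little control over the directions that belong to auxiliary variables. The following notion keeps track of this. We say that a polytope $\Qc\subseteq[0,1]^D$ is \emph{partitioned} if $[D]$ can be partitioned into classes of size $\sqrt D$ whose indicator vectors all belong to $\Qc$.

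By adding unused variables, we may assume that the formula has $n=2^m$ variables, where $n$ exceeds any required constant depending on $c$ and $q$. A literal is a pair $(i,a)$, which asserts that $z_i=a$. A clause is a nonempty set of at most three literals, so there are $O(n^3)$ distinct clauses. We keep the parameters \eqref{eq:params} and set $D=H^2$. The first lemma creates the gap.

\begin{lemma}\label{lem:sat}
In polynomial time, one can compute a formulation of size at most $D^3$ of a polytope $\Qc\subseteq[0,1]^D$ with the following properties. If the formula is satisfiable, then $\Qc$ is partitioned. Otherwise, $\norm{\bm x}^2\le D^{2/c}$ for all $\bm x\in\Qc$.
\end{lemma}

\begin{proof}
Identify $[D]$ with $W\times W$. Let $\Qc_0$ consist of all $\bm x\in[0,1]^D$ for which there are vectors $\bm y_{i,a}\in\Lambda_{i,a}$, one for each literal, such that
\begin{equation}\label{eq:clause}
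\bm x\le\sum_{(i,a)\in\Gamma}\bm y_{i,a}\qquad\text{for every clause }\Gamma .
\end{equation}
The sets $\Lambda_{i,a}$ are nonempty, so $\bm 0\in\Qc_0$. If $\bm z$ satisfies the formula, then $\bm\chi(f_{\bm z})\in\Qc_0$: take $\bm y_{i,z_i}=\bm\chi(f_{\bm z})$ for all $i$, and choose the other vectors arbitrarily in their polytopes.

Suppose that the formula is unsatisfiable, and consider $\bm x\in\Qc_0$ with corresponding vectors $\bm y_{i,a}$. Fix a coordinate $\sigma\in[D]$. Choose an assignment $\bm z$, depending on $\sigma$, with $y_{i,z_i}(\sigma)\ge y_{i,1-z_i}(\sigma)$ for all $i$. This assignment violates some clause $\Gamma$. Each $(i,a)\in\Gamma$ has $a=1-z_i$, and thus $y_{i,a}(\sigma)^2\le y_{i,0}(\sigma)y_{i,1}(\sigma)$. By \eqref{eq:clause} and the Cauchy--Schwarz inequality,
\[
x(\sigma)^2\le3\sum_{(i,a)\in\Gamma}y_{i,a}(\sigma)^2\le3\sum_{i\in[n]}y_{i,0}(\sigma)\,y_{i,1}(\sigma).
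\]
We sum over $\sigma$ and use Theorem~\ref{thm:gadget}(ii) to get $\norm{\bm x}^2\le3n\,q^{3m}\le q^{4m}=D^{2/c}$.

For $r\in W$, let $\Qc_r$ be the image of $\Qc_0$ under the permutation $(s,w)\mapsto(s,w+r)$ of the coordinates. Define $\Qc$ as the convex hull of the union of the sets $\Qc_r$. In the unsatisfiable case, the norm bound carries over to $\Qc$ by convexity. In the satisfiable case, the graphs of the maps $f_{\bm z}+r$, $r\in W$, show that $\Qc$ is partitioned.

It remains to bound the size. Each $\Qc_r$ has a formulation $\bm B_r\bm\xi\le\bm\beta_r$ of size $O(nmH^3+n^3H^2)$, which is $O(H^4)$ because $H\ge n^3$. Following Balas \cite{balas}, we introduce weights $\omega_r\ge0$ with $\sum_r\omega_r=1$, impose $\bm B_r\bm\xi_r\le\omega_r\bm\beta_r$, and let $\bm x$ be the sum of the designated parts of the vectors $\bm\xi_r$. By \eqref{eq:homog}, this is a formulation of $\Qc$. Its size is $O(H^5)$, which is at most $H^6=D^3$ for large $n$.
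\end{proof}

The second lemma makes the size of the formulation almost linear in the dimension.

\begin{lemma}\label{lem:power}
Let $M=D^c$. In polynomial time, one can compute a formulation of size at most $D^3M$ of a polytope $\Qc^*\subseteq[0,1]^M$ with the following properties. If the formula is satisfiable, then $\Qc^*$ is partitioned. Otherwise, $\norm{\bm x}\le D$ for all $\bm x\in\Qc^*$.
\end{lemma}

\begin{proof}
Let $\bm B\bm\xi\le\bm\beta$ be the formulation from Lemma~\ref{lem:sat}, with solution set $\widehat\Qc$. Introduce a copy $\bm\xi_\alpha$ of its variables for every word $\alpha$ over $[D]$ of length $|\alpha|<c$. Put $\omega(\emptyset)=1$. For $\sigma\in[D]$, let $\omega(\alpha\sigma)$ denote the $\sigma$-th designated variable of $\bm\xi_\alpha$. We impose the linear constraints
\[
\bm B\bm\xi_\alpha\le\omega(\alpha)\bm\beta\qquad\text{for all $\alpha$ with }|\alpha|<c,
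\]
and we designate the $M$ variables $\omega(\alpha)$ with $|\alpha|=c$. There are $1+D+\dots+D^{c-1}\le M$ copies, which gives the size bound. By \eqref{eq:homog} and induction on $|\alpha|$, the constraints say exactly that $\bm\xi_\alpha\in\omega(\alpha)\widehat\Qc$ for all $\alpha$, and they imply $0\le\omega(\alpha)\le1$. Hence the solution set is nonempty and bounded.

If the formula is unsatisfiable, then $\sum_\sigma\omega(\alpha\sigma)^2\le D^{2/c}\omega(\alpha)^2$ whenever $|\alpha|<c$. Iterating gives $\sum_{|\alpha|=c}\omega(\alpha)^2\le D^2$. If the formula is satisfiable, let $U_1,\dots,U_c$ be classes of the partition for $\Qc$, with repetitions allowed. Let $\bm\xi^{(k)}\in\widehat\Qc$ project onto the indicator vector of $U_k$. The recursive choice $\bm\xi_\alpha=\omega(\alpha)\bm\xi^{(|\alpha|+1)}$ is feasible and yields the indicator vector of $U_1\times\dots\times U_c$. These products have size $\sqrt M$ and partition $[D]^c$.
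\end{proof}

The last lemma is a standard rounding result, which we use to handle the auxiliary variables.

\begin{lemma}\label{lem:round}
Given a polytope $\Rc$ of dimension $d\ge1$ by rational inequalities, one can compute in polynomial time a rational affine bijection $\psi$ from $\RR^d$ onto the affine hull of $\Rc$ such that $(4d^2)^{-1}\BB^d\subseteq\psi^{-1}(\Rc)\subseteq\BB^d$.
\end{lemma}

\begin{proof}
The affine hull can be found by linear programming, so we may assume that $\Rc\subset\RR^d$. By \cite[Theorem~4.6.1]{GLS}, one can compute in polynomial time a rational ellipsoid $\{\bm x:(\bm x-\bm x_0)^\top\bm G(\bm x-\bm x_0)\le1\}$ that contains $\Rc$ and that lies in $\Rc$ after being shrunk about $\bm x_0$ by the factor $(d+1)\sqrt d\le2d^2$. Compute a rational factorization $\bm G=\bm V^\top\bm\Delta\bm V$ with $\bm\Delta$ diagonal, and a rational diagonal matrix $\bm\Theta$ with $\frac12\sqrt{\Delta_{ii}}\le\Theta_{ii}\le\sqrt{\Delta_{ii}}$. The map given by $\psi^{-1}(\bm x)=\bm\Theta\bm V(\bm x-\bm x_0)$ has the required property.
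\end{proof}

\noindent To prove the theorem, we split each coordinate of $\Qc^*$ into so many new coordinates that the auxiliary variables form a negligible part of the dimension.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an integer $c\ge\max\{3,1/\varepsilon\}$. Let $\Rc$ be the solution set of the formulation in Lemma~\ref{lem:power}, and let $d\le D^3M$ be its dimension. We have $d\ge1$, since the weights $\omega_r$ in the copy $\bm\xi_\emptyset$ range over a simplex with $H$ vertices. Take $\psi$ from Lemma~\ref{lem:round} and put $\Rc'=\psi^{-1}(\Rc)$. Let $\bm x(\bm a)\in\RR^M$ be the designated part of $\psi(\bm a)$, so that $\bm x(\cdot)$ is affine and maps $\Rc'$ onto $\Qc^*$. With $L=D^4$, define
\begin{equation}\label{eq:P}
\Pc=\Big\{(\bm a,\bm X)\in\RR^d\times\RR^{M\times L}:\ \bm a\in\Rc',\ \ \bm X\ge\bm 0,\ \ \bm X\ee\le\bm x(\bm a)+\tfrac1M\ee\Big\}.
\end{equation}
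This polytope can be computed in polynomial time. It is bounded, and it has nonempty interior because it contains $\Rc'\times[0,1/(ML)]^{M\times L}$. Its dimension $K=d+ML$ and its number of inequalities $J$ satisfy
\begin{equation}\label{eq:dims}
D^{c+4}\le K\le2D^{c+4},\qquad d/K\le1/D,\qquad J\le D^3M+ML+M\le2K .
\end{equation}

Suppose that the formula is unsatisfiable, and let $(\bm a,\bm X)\in\Pc$. Since $\bm X$ is nonnegative, we have $\norm{\bm X}\le\norm{\bm X\ee}\le\norm{\bm x(\bm a)}+1\le D+1$. Thus
\[
\norm{(\bm a,\bm X)}\le D+2\le2K^{1/(c+4)}\le K^\varepsilon
\]
for large $n$. This proves (ii).

Now suppose that the formula is satisfiable, and let $\E(\bm A,\bm b)$ contain $\Pc$. Then
\begin{equation}\label{eq:diff}
\norm{\bm A(\bm v-\bm v')}\le2\qquad\forall\bm v,\bm v'\in\Pc .
\end{equation}
We use this to bound the columns of $\bm A$. Denote by $\bm A_i$ the column that belongs to $a_i$, and by $\bm A_{\sigma\ell}$ the column that belongs to $X_{\sigma\ell}$. The two points $(\pm\ee_i/(4d^2),\bm 0)$ lie in $\Pc$, so $\norm{\bm A_i}\le4d^2$.

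Next, fix $\ell\in[L]$ and a class $U$ of the partition for $\Qc^*$. Choose $\bm a\in\Rc'$ such that $\bm x(\bm a)$ is the indicator vector of $U$. For a sign vector $\bm\zeta\in\{-1,1\}^U$, let $\bm X^+$ and $\bm X^-$ be the $0$--$1$ matrices with ones exactly at the positions $(\sigma,\ell)$, $\sigma\in U$, for which $\zeta_\sigma=1$ and $\zeta_\sigma=-1$, respectively. Both $(\bm a,\bm X^+)$ and $(\bm a,\bm X^-)$ lie in $\Pc$, so \eqref{eq:diff} gives $\norm{\sum_{\sigma\in U}\zeta_\sigma\bm A_{\sigma\ell}}^2\le4$. Averaging over $\bm\zeta$ yields $\sum_{\sigma\in U}\norm{\bm A_{\sigma\ell}}^2\le4$. As $|U|=M^{1/2}$, the inequality of arithmetic and geometric means implies
\[
\prod_{\sigma\in U}\norm{\bm A_{\sigma\ell}}\le\big(2M^{-1/4}\big)^{|U|}.
\]
We multiply these bounds over all $U$ and $\ell$. By Hadamard's inequality, $\det(\bm A)\le(4d^2)^d(2M^{-1/4})^{K-d}$, and therefore
\[
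\Rad(\E(\bm A,\bm b))\ge\frac{M^{1/4}}2\,\big(2d^2M^{1/4}\big)^{-d/K}.
\]
For large $n$, we have $2d^2M^{1/4}\le D^{3c+7}\le2^D$. Together with \eqref{eq:dims}, this gives
\[
\Rad(\E(\bm A,\bm b))\ge\frac{D^{c/4}}4\ge\frac14\Big(\frac K2\Big)^{\frac14-\frac1{c+4}}\ge K^{1/4-\varepsilon},
\]
where the last step holds for large $n$ because $1/(c+4)<\varepsilon$. This proves (i).
\end{proof}

\subsection{Tightness of the Exponent}\label{sec:tight}

The ellipsoid $\Esdp$ of Mittal and Hanasusanto \cite{MH} minimizes $-\log\det(\bm A)$ over all $(\bm A,\bm b)$ for which there is an entrywise nonnegative symmetric matrix $\bm N\in\RR^{J\times J}$ with
\begin{equation}\label{eq:sdp}
\norm{\bm A\bm x+\bm b}^2+(\bm t-\bm S\bm x)^\top\bm N(\bm t-\bm S\bm x)\le1\qquad\forall\bm x\in\RR^K .
\end{equation}
By a Schur complement, \eqref{eq:sdp} is a linear matrix inequality in $(\bm A,\bm b,\bm N)$, and it implies $\Pc\subseteq\E(\bm A,\bm b)$. The following estimate is a short variation on randomized rounding in the spirit of \cite{NRT}. We include it only so that the tightness of Theorem~\ref{thm:main} can be verified within this article.

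\begin{proposition}\label{prop:upper}
Let $\Pc$ satisfy Assumption~\ref{as:set}, and put $\rho=\big(1+\sqrt{8K\ln(2eJ)}\big)^{1/2}$. If $\E(\bm A,\bm b)$ contains $\Pc$, then $(\bm A/\rho,\bm b/\rho)$ satisfies \eqref{eq:sdp} for some $\bm N\ge\bm 0$. In particular, $\Rad(\Esdp)\le\rho\,\Rad(\Emve)$.
\end{proposition}

\begin{proof}
See Appendix~\ref{app:upper}.
\end{proof}

If $J$ is bounded by a polynomial in $K$, then $\rho=K^{1/4+o(1)}$. For this class of polytopes, the factor $K^{1/4+o(1)}$ is therefore achievable in polynomial time, while the factor $K^{1/4-\varepsilon}$ is NP-hard. In particular, unless $\mathrm P=\mathrm{NP}$, no polynomial-time level of any hierarchy for the copositive reformulation in \cite{MH} has a better worst-case exponent than \eqref{eq:sdp}.

\section{Application to Quadratic Programming and Computational Convexity}\label{sec:apps}

Theorem~\ref{thm:main} bounds the radius of a ball in one case and the radius of every enclosing ellipsoid in the other. The same instances are therefore hard for several other measures of the size of $\Pc$.

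\begin{corollary}\label{cor:apps}
Fix $\varepsilon\in(0,1/4)$. For polytopes that satisfy Assumption~\ref{as:set} and have $J\le2K$, it is NP-hard to estimate
\begin{enumerate}[(i)]
\item the value $\max_{\bm x\in\Pc}\norm{\bm x}^2$ within a factor of $K^{1/2-\varepsilon}$;
\item the Euclidean diameter or circumradius of $\Pc$ within a factor of $K^{1/4-\varepsilon}$;
\item the $K$-th root of the largest volume of a simplex in $\Pc$ within a factor of $K^{1/4-\varepsilon}$.
\end{enumerate}
In each case, an estimate within the factor obtained by replacing $-\varepsilon$ with $+o(1)$ can be computed in polynomial time.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\eta=\varepsilon/5$ in place of $\varepsilon$, padding the formula so that $K$ is large. In the unsatisfiable case, the maximum norm, the circumradius and the diameter are at most $2K^\eta$. Each of these three numbers is the radius of some ball that contains $\Pc$. In the satisfiable case, each is therefore at least $K^{1/4-\eta}$. This proves hardness in (i) and (ii).

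For (iii), let $V$ be the largest Lebesgue volume of a simplex in $\Pc$. It suffices to recall the classical bounds
\begin{equation}\label{eq:simplex}
e^{-1/2}\Rad(\Emve)\le(K!\,V)^{1/K}\le2\Rad(\Emve).
\end{equation}
To verify them, apply an affine map so that $\Emve=\BB^K$. The upper bound is then Hadamard's inequality. By John's theorem \cite{john}, there is a probability distribution on $\Pc$ with mean $\bm 0$ and covariance $\Ib/K$. Draw $K+1$ independent points from it, and append a $1$ to each. The matrix with these columns has expected squared determinant $(K+1)!\,K^{-K}\ge e^{-K}$. The absolute value of that determinant never exceeds $K!\,V$, which gives the lower bound.

For the last assertion, we minimize the radius of a ball subject to \eqref{eq:sdp}, with the center either fixed at the origin or free. By Proposition~\ref{prop:upper}, this estimates the maximum norm or the circumradius within the factor $\rho$. The diameter is within a factor of two of the circumradius, and case (iii) follows from \eqref{eq:simplex}.
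\end{proof}

\begin{remark}[Relative error]
In \cite{BR}, a point $\bm x\in\Pc$ is a $\mu$-approximation for maximizing $f$ over $\Pc$ if $f_{\max}-f(\bm x)\le\mu(f_{\max}-f_{\min})$. For $f=\norm{\cdot}^2$, such a point has $f(\bm x)\ge(1-\mu)f_{\max}$. Hence it is NP-hard to find a $(1-K^{-1/2+\varepsilon})$-approximation in quadratic programming, even when the function to be maximized is convex.
\end{remark}

\begin{remark}[Symmetric polytopes]
If $\Pc=-\Pc$, then $\max_{\bm x\in\Pc}\norm{\bm x}^2$ can be approximated within $O(\log J)$ \cite{NRT}. Corollary~\ref{cor:apps} shows that no comparable guarantee holds without symmetry unless $\mathrm P=\mathrm{NP}$.
\end{remark}

\section{Conclusions}\label{sec:conc}

We have shown that the radius of the L\"owner--John ellipsoid of a polytope with at most $2K$ facets is NP-hard to approximate within $K^{1/4-\varepsilon}$. The SDP of Mittal and Hanasusanto is thus optimal in the worst case up to a factor of $K^{o(1)}$, unless $\mathrm P=\mathrm{NP}$. The same reduction gives the optimal exponents for Euclidean norm maximization, the diameter, the circumradius and the largest inscribed simplex. These results are asymptotic. The degree of the reduction grows as $\varepsilon$ decreases, so they do not conflict with the good performance observed in \cite{MH} in moderate dimensions.

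Two questions remain. First, our bounds leave a factor of $K^{o(1)}$ undetermined, and it is not clear whether a logarithmic dependence on $J$ is necessary for all polynomial-time algorithms. Second, the lower bound applies to every class of sets that includes polytopes, but Proposition~\ref{prop:upper} does not. It would be interesting to know whether the threshold for sets defined by linear matrix inequalities is larger than $K^{1/4}$.

\appendix

\section{Proof of Proposition~\ref{prop:upper}}\label{app:upper}

We discard the zero rows of $\bm S$. After the change of variables $\bm x\mapsto\bm A\bm x+\bm b$, we may assume that $\Pc\subseteq\BB^K$. We must find $\bm N\ge\bm 0$ such that
\begin{equation}\label{eq:cert}
\norm{\bm x}^2+(\bm t-\bm S\bm x)^\top\bm N(\bm t-\bm S\bm x)\le\rho^2\qquad\forall\bm x\in\RR^K .
\end{equation}
Put $\bar{\bm S}=\begin{bmatrix}-\bm S&\bm t\end{bmatrix}$. The problem of minimizing the constant on the right-hand side of \eqref{eq:cert} over $\bm N\ge\bm 0$ is the conic dual of
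\begin{equation}\label{eq:moment}
\textnormal{maximize}\ \ \tr(\bm X)\qquad\textnormal{subject to}\qquad\bm Y=\begin{bmatrix}\bm X&\bm\mu\\\bm\mu^\top&1\end{bmatrix}\succeq\bm 0,\qquad\bar{\bm S}\bm Y\bar{\bm S}^\top\ge\bm 0,
\end{equation}
where the last inequality is entrywise. The moments of the uniform distribution on $\Pc$ are strictly feasible in \eqref{eq:moment}. A strictly feasible conic program with a finite optimal value has a dual that attains the same value \cite{BN}. Moreover, the strictly feasible points are dense in the feasible set. It therefore suffices to prove $\tr(\bm X)\le\rho^2$ for every strictly feasible $\bm Y$.

Let $\bm s=\bm t-\bm S\bm\mu$ and $\bm\Sigma=\bm X-\bm\mu\bm\mu^\top$, so that $\bar{\bm S}\bm Y\bar{\bm S}^\top=\bm s\bm s^\top+\bm S\bm\Sigma\bm S^\top$. Since $\Pc$ is bounded, Gordan's theorem gives a nonzero $\bm\pi\ge\bm 0$ with $\bm S^\top\bm\pi=\bm 0$. Evaluating $\bm\pi^\top(\bm t-\bm S\bm x)$ at an interior point shows that $\bm t^\top\bm\pi>0$, so we may assume $\bm t^\top\bm\pi=1$. Then $\bm s=\bar{\bm S}\bm Y\bar{\bm S}^\top\bm\pi>\bm 0$. In particular, $\bm\mu\in\Pc$.

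For $j\in[J]$, define $\bm w_j=\bm\Sigma\bm S^\top\ee_j/s_j$. We have
\[
\bm t-\bm S(\bm\mu-\bm w_j)=\big(\bm s\bm s^\top+\bm S\bm\Sigma\bm S^\top\big)\ee_j/s_j\ge\bm 0 .
\]
Thus both $\bm\mu$ and $\bm\mu-\bm w_j$ lie in $\Pc$, and $\norm{\bm w_j}\le2$. For $\bm u\in\RR^K$, let $\kappa(\bm u)=\max_j|\bm w_j^\top\bm u|$. The $j$-th entry of $\bm S\bm\Sigma\bm u$ equals $s_j\bm w_j^\top\bm u$. Hence the two points $\bm\mu\pm\bm\Sigma\bm u/\kappa$ lie in $\Pc\subseteq\BB^K$ for every $\kappa>\kappa(\bm u)$, and it follows that $\norm{\bm\Sigma\bm u}\le\kappa(\bm u)$.

Now let $\bm u$ be a standard Gaussian vector. A union bound gives $\PP(\kappa(\bm u)^2>r)\le\min\{1,2Je^{-r/8}\}$ for $r\ge0$. Integrating over $r$, we obtain
\[
\tr(\bm\Sigma^2)=\EE\big[\norm{\bm\Sigma\bm u}^2\big]\le\EE\big[\kappa(\bm u)^2\big]\le8\ln(2eJ).
\]
Finally, $\tr(\bm X)=\norm{\bm\mu}^2+\tr(\bm\Sigma)\le1+\sqrt{K\tr(\bm\Sigma^2)}\le\rho^2$. \qed

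\end{document}
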